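\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\bbC{{\mathbb C}}
\def\bbF{{\mathbb F}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\la{\lambda}
\def\ka{\kappa}
\def\eps{\varepsilon}
\def\lc{\lesssim}
\def\gc{\gtrsim}
\def\Re{\operatorname{Re}}
\def\dist{\operatorname{dist}}
\def\Br{\operatorname{Br}}

\begin{document}

\title[Decay of oscillatory integral operators]
{Decay of oscillatory integral operators with one real or complex variable of integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

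\begin{abstract}
We find the rate of decay of an oscillatory integral operator with an arbitrary smooth phase $S(x,t)$, where $x\in\bbR^n$ and $t\in\bbR$. For every $n$, and whenever $q\ge\min(p,2)$, the $L^p\to L^q$ norm agrees up to a factor $\la^\eps$ with the lower bound given by Knapp examples. No nondegeneracy or homogeneity is assumed. The case $p=q=2$ answers, in $n+1$ variables, the question that Phong and Stein answered in $1+1$ variables.

The same holds for holomorphic phases on $\bbC^n\times\bbC$. There the $L^2$ decay rate is the log canonical threshold of an ideal that can be read off from the Taylor series of $S$. These results follow from an estimate for polynomial phases which is uniform over all polynomials of a given degree and size.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $S(x,t)$ be a smooth real function of $x\in\bbR^n$ and $t\in\bbR$, and let $\psi$ be a smooth cutoff function. We are concerned with inequalities of the form
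\begin{equation}\label{problem}
\Big\|\int e^{i\la S(\cdot,t)}\psi(\cdot,t)f(t)\,dt\Big\|_{L^q(\bbR^n)}
\le C\la^{-\sigma}\|f\|_{L^p(\bbR)},\qquad \la\ge2 .
\end{equation}
The problem is to find the supremum of the admissible $\sigma$ when $S$ may degenerate in any way. For $n=1$ the basic result is the following.

\begin{theorem}{\rm (\cite{PS})}\label{PSthm}
Let $n=1$ and let $S=\sum c_{jk}x^jt^k$ be real analytic. Let $\delta$ be the least number such that $(\delta,\delta)$ lies in the convex hull of the quadrants $(j,k)+[0,\infty)^2$ with $j,k\ge1$ and $c_{jk}\ne0$. If $\psi$ is supported close to the origin, then \eqref{problem} holds with $p=q=2$ and $\sigma=1/(2\delta)$. This exponent is best possible if $\psi(0,0)\neq0$.
\end{theorem}

Smooth phases with $n=1$ were treated by Seeger \cite{Se}, Rychkov \cite{Ry} and Greenblatt \cite{Gb}, and the sharp $L^p\to L^p$ bounds for analytic phases are due to Xiao \cite{Xi}.

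For $n\ge2$ sharp results have been confined to special classes of phases. If the vectors $\partial_t^j\nabla_xS$, $1\le j\le n$, are linearly independent, there are the theorems of H\"ormander \cite{Ho}, Bak and Lee \cite{BL}, and Bak, Oberlin and Seeger \cite{BOS}. If $S$ is linear in $x$, then \eqref{problem} is a Fourier restriction estimate for a curve; see \cite{Ch,Dr,St}, and \cite{BH,dD} for complex curves. Tang \cite{Ta}, Greenleaf, Pramanik and Tang \cite{GPT}, and Xu and Yan \cite{XY} considered homogeneous polynomials satisfying additional conditions. Xu \cite{Xu} found the $L^4$ decay for the phase $x_1^2t+x_2t^2$. To our knowledge the general problem has remained open even for polynomial phases with $n=2$ and $p=q=2$.

\medskip
{\sl Notation.} The letter $\bbF$ stands for $\bbR$ or $\bbC$, and $\ka\in\{1,2\}$ is its real dimension. We put $Q=[0,1)^\ka\subset\bbF$, and a {\it cube} of side $\ell$ is a set $t_0+\ell Q$. The open ball of radius $s$ about the origin of $\bbF^n$ is $B_s$, and $|U|$ is the Lebesgue measure of $U$. We write $f_I=f\chi_I$. Throughout,
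\[ 1<p\le\infty,\qquad 1<q<\infty,\qquad 1/r=\max(1/q-1/p,\,0). \]
The relation $A\lc B$ means $A\le CB$. The constant may depend on $n$, $p$, $q$, $\eps$ and on degrees of polynomials, but never on their coefficients or on $\la$. In statements about a fixed phase it may also depend on that phase, its domain and the cutoff.

\medskip
{\sl Real and complex phases.} A {\it phase} on an open set $\Omega\subset\bbF^n\times\bbF$ is a real $C^\infty$ function if $\bbF=\bbR$, and a holomorphic function if $\bbF=\bbC$. For $\psi\in C_c^\infty(\Omega)$ put
\[ T_\la f(x)=\int_{\bbF}e^{i\la\Re S(x,t)}\psi(x,t)f(t)\,dt,\qquad x\in\bbF^n, \]
where $dt$ is Lebesgue measure on $\bbF$.

\begin{defn}
Let $U\subset\bbF^n$ be measurable and let $I$ be a cube. The rectangle $U\times I$ is $b$-flat for $S$ if
\[ |S(x,t)-S(x,t')-S(x',t)+S(x',t')|\le b\qquad(x,x'\in U,\ t,t'\in I). \]
It is flat if it is $1$-flat. The Knapp constant of $S$ on a set $\Omega$ is
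\[ \cK(S,\Omega)=\sup\big\|\big(|U_\nu|^{1/q}|I_\nu|^{1/p'}\big)_\nu\big\|_{\ell^r}, \]
where the supremum is over finite families of flat rectangles $U_\nu\times I_\nu\subset\Omega$ with pairwise disjoint $I_\nu$.
\end{defn}

For $p\le q$ this is just the supremum of $|U|^{1/q}|I|^{1/p'}$ over single flat rectangles. Our main result says that these examples are the only obstruction to decay.

\begin{theorem}\label{main}
Let $n\ge1$, let $S$ be a phase on a bounded open set $\Omega$, and let $\psi\in C_c^\infty(\Omega)$. Let $\Omega'$ be a compact set on which $\psi$ has no zeros. If $q\ge\min(p,2)$, then for all $\eps>0$ and $\la\ge2$,
\begin{equation}\label{mainest}
\cK(\la S,\Omega')\lc\|T_\la\|_{L^p\to L^q}\lc\la^\eps\,\cK(\la S,\Omega).
\end{equation}
\end{theorem}

The upper bound comes from the following uniform estimate.

\begin{theorem}\label{polthm}
Let $S$ be a polynomial on $\bbF^n\times\bbF$ of degree at most $N$, whose coefficients lie in $\bbF$ and have modulus at most $R$, where $R\ge2$. Put $Tf(x)=\int_Qe^{i\Re S(x,t)}f(t)\,dt$. Then for every $\eps>0$,
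\[ \|Tf\|_{L^q(B_1)}\le C(n,N,p,q,\eps)\,R^\eps\,\cK(S,B_2\times Q)\,\|f\|_{L^p(Q)} . \]
\end{theorem}

\medskip
{\sl Analytic phases.} Let $\sigma(S)$ be the supremum of those $\sigma$ for which the origin has a neighborhood $\Omega$ such that $\|T_\la\|_{L^p\to L^q}=O(\la^{-\sigma})$ for every $\psi\in C_c^\infty(\Omega)$. If $S$ is analytic, write
\[ S(x,t)=S(x,0)+S(0,t)-S(0,0)+\sum_{j\ge1}A_j(x)\,t^j, \]
and assume that some $A_j$ is not identically zero. Put
\begin{equation}\label{G}
\beta=q/p',\qquad G(x,s)=\sum_{j\ge1}|A_j(x)|\,|s|^{j/\beta}.
\end{equation}
Let $c_\bbC$ be the supremum of the $c$ for which $G^{-2c}$ is integrable near the origin of $\bbC^{n+1}$. For real $S$, define $c_\bbR$ in the same way with $G^{-c}$ and $\bbR^{n+1}$.

\begin{theorem}\label{anthm}
Let $n\ge1$ and $1<p\le q<\infty$.

$(i)$ If $\bbF=\bbC$, then $\sigma(S)=2c_\bbC/q$.

$(ii)$ If $\bbF=\bbR$ and $S$ is real analytic, then $c_\bbC/q\le\sigma(S)\le c_\bbR/q$.
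\end{theorem}

Thus the $L^2$ decay rate of a holomorphic phase is the log canonical threshold of the ideal generated by the functions $A_j(x)t^j$.

\begin{remark}
Suppose that each nonzero $A_j$ is a monomial $x^{\alpha_j}$ times a function not vanishing at $0$. Form the convex hull of the orthants $(\alpha_j,j/\beta)+[0,\infty)^{n+1}$, and let $(\delta,\dots,\delta)$ be its first point on the diagonal. Then $G$ is comparable to the sum of the terms $|x^{\alpha_j}||s|^{j/\beta}$ belonging to the vertices. Hence $c_\bbR=c_\bbC=1/\delta$, and
\[ \sigma(S)=\ka/(q\delta). \]
The hypothesis is automatic for $n=1$, so we obtain the exponent of Theorem \ref{PSthm} and its holomorphic counterpart. For $S=\sum x_jt^j$ we get $\sigma(S)=\ka n/q$ when $q\ge p$ and $q\ge p'(n^2+n)/2$, in agreement with \cite{Dr,BH}.

The upper bound in $(ii)$ can be strict. Take $p=q=2$ and $S=(|x|^2-t)^3$ with $x\in\bbR^3$. Here $c_\bbR/2=5/12$, while flat rectangles in which $U$ is a thin spherical shell show that $\sigma(S)\le1/3$.
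\end{remark}

\begin{remark}
The factor $\la^\eps$ in \eqref{mainest} cannot be replaced by a constant. For $S=x_1t+x_2t^2$ and $p=q=4$ the Knapp constant is comparable to $\la^{-1/2}$, and the norm is larger by a factor $(\log\la)^{1/4}$; see \cite{Ho}. We do not determine such factors, so our theorems do not contain the endpoint results quoted above. For $q<\min(p,2)$ the upper bound in \eqref{mainest} is still valid, but we do not claim that it is sharp.
\end{remark}

\medskip
{\sl The method.} Our argument has parallels with the work of Bak and Ham \cite{BH} on complex curves. Building on \cite{DW}, they cut the plane into boundedly many convex sets, on each of which the argument of the relevant polynomial stays in a narrow sector. This prevents cancellation in integrals over segments. It gives a uniform lower bound for a Jacobian, and from it an $L^2$ estimate for a product of extension operators, as in \cite{Ch,Dr}.

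We carry out an analogous decomposition in the other variable. A polynomial phase turns $T$ into the extension operator of the moment curve, evaluated along a polynomial map $\Phi(x)$. We cut a $k$-dimensional algebraic manifold into boundedly many quasi-convex pieces whose tangent spaces stay in a narrow cone. On each piece a $k$-fold product obeys an $L^2$ estimate. Using all $k$ at once, we show that the set where many factors are large carries little more mass than a single ball. That step rests on a device also used in \cite{BH}, the domination of a polynomial by one of its terms on a gap annulus.

The reduction to products is the broad--narrow argument of Bourgain and Guth \cite{BG}. It was applied to curves and general measures by Ham and Lee \cite{HL}, and to a degenerate phase in \cite{Xu}. Our use of maximal Jacobians to measure balls is modelled on Nagel, Stein and Wainger \cite{NSW} and on Tao and Wright \cite{TW}.

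\medskip
{\sl Organization of this paper.} The lower bound in \eqref{mainest} occupies Section 2. Sections 3 and 4 give the Jacobian bound and the $L^2$ estimate, and Section 5 the comparison with a ball. We prove Theorem \ref{polthm} in Section 6 and deduce Theorems \ref{main} and \ref{anthm} in Section 7.

\section{Optimality of the Knapp constant}

We shall use the following observation twice. Multiplying the kernel of an operator by a function $a(x,t)$ increases its $L^p\to L^q$ norm by a factor of at most $C\|\widehat a\|_1$. Indeed, Fourier inversion writes $a$ as an average of products of a unimodular function of $x$ and one of $t$.

\begin{proposition}\label{lower}
The first inequality in \eqref{mainest} holds.
\end{proposition}

\begin{proof}
Choose $a\in C_c^\infty$ with $a\psi=1$ on $\Omega'$. By the observation, we may assume that $\psi=1$ on $\Omega'$. Let $U_\nu\times I_\nu\subset\Omega'$ be flat for $\la S$, with the $I_\nu$ disjoint. Pick $x_\nu\in U_\nu$ and put
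\[ f_\nu(t)=|I_\nu|^{-1/p}e^{-i\la\Re S(x_\nu,t)}\chi_{I_\nu}(t),\qquad k_\nu=|U_\nu|^{1/q}|I_\nu|^{1/p'} . \]
For $x\in U_\nu$, the argument of the integrand in $T_\la f_\nu(x)$ varies by at most $1$. Hence $\|T_\la f_\nu\|_q\ge k_\nu/2$, which settles the case $p\le q$.

Let $p>q\ge2$ and $f=\sum\pm b_\nu f_\nu$, with independent random signs. The expectation of $|T_\la f|^q$ is at least $(\sum|b_\nu T_\la f_\nu|^2)^{q/2}\ge\sum|b_\nu T_\la f_\nu|^q$. Therefore
$\|(b_\nu k_\nu)\|_{\ell^q}\le2\|T_\la\|\,\|(b_\nu)\|_{\ell^p}$
for all $(b_\nu)$, and so $\|(k_\nu)\|_{\ell^r}\le2\|T_\la\|$.
\end{proof}

For polynomials the tolerance in the definition of flatness is immaterial.

\begin{lemma}\label{tol}
Let $S$ be a polynomial of degree at most $N$, and let $U\times I$ be $b$-flat. Then $U$ is a union of at most $C(N,b)$ measurable sets $U'$ such that $U'\times I$ is $\frac12$-flat.
\end{lemma}

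\begin{proof}
The oscillation over $I$ is a norm on the polynomials in $t$ of degree at most $N$, modulo constants. This space has real dimension at most $2N$, and the set $\{S(x,\cdot):x\in U\}$ has diameter at most $b$ in it. Cover that set by balls of radius $1/4$.
\end{proof}

\section{A lower bound for the Jacobian}

Fix $N\ge1$. For $y\in\bbF^N$ put $P_y(t)=y_1t+\dots+y_Nt^N$. Let $H$ be a large integer, and let $\cD_j$ be the partition of $Q$ into cubes of side $H^{-j}$. If $\tau\in\cD_1$ has center $c$, put $\tau^*=\{t\in\bbF:|t-c|\le1/H\}$. The closure of $\tau$ lies in the interior of $\tau^*$.

Let $V\subset\bbF^N$ be an $\bbF$-subspace with basis $y^1,\dots,y^k$, where $k\ge1$, and put
\[ J(t_1,\dots,t_k)=\det\big(P'_{y^a}(t_b)\big)_{a,b=1}^k . \]
This is the Jacobian of $(t_1,\dots,t_k)\mapsto\sum_b\gamma(t_b)$ for the curve $\gamma=(P_{y^1},\dots,P_{y^k})$. It is essential that the number $M$ below does not depend on $H$.

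\begin{lemma}\label{jac}
There is an integer $M=M(N)$ with the following property. For every $V$, every collection $\cT$ of $M$ cubes of $\cD_1$ contains cubes $\tau_1,\dots,\tau_k$, with centers $c=(c_1,\dots,c_k)$, such that $J(c)\ne0$ and
\[ |J(t)/J(c)-1|\le1/2\qquad\text{on }\tau_1^*\times\dots\times\tau_k^* . \]
\end{lemma}

\begin{proof}
The polynomials $P'_{y^a}$ are linearly independent, so $J\not\equiv0$. Its degree in each variable is less than $N$. Call a $k$-tuple $c$ of centers of cubes of $\cT$ {\it bad} if, for some multi-index $\alpha$ and some $b$, the polynomial
\[ z\mapsto\partial^\alpha J(c_1,\dots,c_{b-1},z,c_{b+1},\dots,c_k) \]
is not identically zero and has a complex root within distance $4N^2/H$ of $c_b$. Given $\alpha$, $b$ and the other centers, this happens for at most $N(8N^2+1)^2$ values of $c_b$. So there are at most $C(N)M^{k-1}$ bad tuples. If $M>C(N)$, some tuple $c$ is not bad.

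Logarithmic differentiation gives $|\partial_b\partial^\alpha J(c)|\le\frac H{4N}|\partial^\alpha J(c)|$ for all $\alpha$ and $b$. Hence $|\partial^\alpha J(c)|\le(\frac H{4N})^{|\alpha|}|J(c)|$. It follows that $J(c)\ne0$, and Taylor's formula yields
$|J(t)/J(c)-1|\le e^{k/(4N)}-1<1/2$.
\end{proof}

From now on $M$ is this number and $H\ge M$.

\begin{lemma}\label{cone}
For each $V$ there is $\eps_V=\eps_V(N,H)>0$ with the following property. Every collection $\cT$ of $M$ cubes of $\cD_1$ contains $\tau_1,\dots,\tau_k$ such that
\begin{equation}\label{nonstat}
\max_{1\le b\le k}\ \min_{t\in\tau_b^*}|P_y'(t)|\ge\eps_V|y|
\qquad\text{whenever }\dist(y,V)\le\eps_V|y| .
\end{equation}
\end{lemma}

\begin{proof}
Take the cubes of Lemma \ref{jac}. If $y\in V\setminus\{0\}$ and $P_y'$ had a zero $t_b$ in each $\tau_b^*$, we would have $J(t_1,\dots,t_k)=0$. So the left side of \eqref{nonstat} is positive on $V\setminus\{0\}$. It is also continuous and homogeneous of degree one in $y$, and there are only finitely many collections $\cT$.
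\end{proof}

\section{An $L^2$ estimate on semialgebraic manifolds}

A subset of a real Euclidean space has {\it complexity} at most $D$ if it is a Boolean combination of at most $D$ sets $\{h>0\}$, with $h$ a real polynomial of degree at most $D$. We use the following standard facts; see \cite{BCR}. A set defined from data of bounded complexity by a first-order formula of bounded length has bounded complexity. Polynomial maps do not raise dimension. In a semialgebraic set of dimension $e$, the points near which the set is not a $C^1$ submanifold of dimension $e$ form a subset of smaller dimension.

We also need the version with parameters of a theorem of Kurdyka, due to Kurdyka and Parusi\'nski. Since the sets of complexity at most $D$ are the fibers of finitely many semialgebraic families, it gives the following.

\begin{theorem}{\rm (\cite{Ku,KP})}\label{KPthm}
There is a constant $\Lambda=\Lambda(m)$ such that every subset of $\bbR^m$ of complexity at most $D$ is a union of at most $C(m,D)$ sets $\Gamma$ with this property: any $y,y'\in\Gamma$ are joined in $\Gamma$ by an arc of length at most $\Lambda|y-y'|$.
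\end{theorem}

By a {\it $k$-manifold} we mean a semialgebraic $C^1$ submanifold of $\bbF^N$ whose tangent spaces are $\bbF$-subspaces of dimension $k$ over $\bbF$.

\begin{defn}
Let $\rho\ge1$. An open set $X\subset\bbF^N$ is $\rho$-thin, with constants $(C_D)_{D\ge1}$, if for every $k\ge1$ and every $k$-manifold $\Sigma$ of complexity at most $D$, the set $X\cap\Sigma$ can be covered by $C_D\,\rho^{\ka k}$ balls of radius $1$.
\end{defn}

For $g\in L^2(Q)$ and $\theta>0$, put $Eg(y)=\int_Qe^{i\Re P_y(t)}g(t)\,dt$ and
\[ X(g,\theta)=\{y\in\bbF^N:\ |Eg_\tau(y)|>\theta\text{ for at least $M$ cubes }\tau\in\cD_1\}. \]
This set is open, and it is empty unless $\theta<\|g\|_2$.

\begin{proposition}\label{trace}
If $\rho^\ka=\theta^{-2}\|g\|_2^2\ge1$, then $X(g,\theta)$ is $\rho$-thin, with constants $C_D$ depending only on $D$, $N$ and $H$.
\end{proposition}

\begin{proof}
{\sl Step 1. Decomposition of $\Sigma$.} Let $\Lambda=\Lambda(\ka N)$. By compactness of the Grassmannian, there is a finite list of $k$-dimensional $\bbF$-subspaces $V$, depending only on $N$ and $H$, such that every $k$-dimensional $\bbF$-subspace lies in one of the cones
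\begin{equation}\label{narrow}
\{y:\ \dist(y,V)\le\Lambda^{-1}\eps_V|y|\}.
\end{equation}
For $V$ in the list, the points of $\Sigma$ whose tangent space lies in \eqref{narrow} form a set of bounded complexity. Split it by Theorem \ref{KPthm}, and let $\Gamma$ be one of the pieces. Given $y,y'\in\Gamma$, integrate the unit tangent vector along the arc that joins them. This vector lies in \eqref{narrow} almost everywhere, and so
\begin{equation}\label{secant}
\dist(y-y',V)\le\eps_V|y-y'|,\qquad y,y'\in\Gamma .
\end{equation}

{\sl Step 2. Almost orthogonality.} Fix $\Gamma$ and a collection $\cT$ of $M$ cubes; the number of choices is bounded. Let $Y$ be a finite $1$-separated set of points $y\in\Gamma$ at which $|Eg_\tau(y)|>\theta$ for all $\tau\in\cT$. It suffices to show that $\#Y\lc\rho^{\ka k}$.

Let $\tau_1,\dots,\tau_k\in\cT$ be as in Lemma \ref{cone}. Choose smooth real functions $\zeta_b$, supported in $\tau_b^*$ and equal to $1$ on $\tau_b$, and put
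\[ e_y(t_1,\dots,t_k)=\prod_{b=1}^ke^{-i\Re P_y(t_b)}\zeta_b(t_b). \]
The inner product $\langle e_y,e_{y'}\rangle$ in $L^2(\bbF^k)$ is a product of $k$ integrals with phase $-\Re P_{y-y'}$. The real gradient of this phase has length $|P'_{y-y'}|$, and all its derivatives are $O(|y-y'|)$. By \eqref{nonstat} and \eqref{secant}, in at least one of the integrals the gradient has length at least $\eps_V|y-y'|$ throughout. Integration by parts in that integral gives
\[ |\langle e_y,e_{y'}\rangle|\lc(1+|y-y'|)^{-2N-1},\qquad y,y'\in Y. \]
By Schur's test the Gram matrix of $(e_y)_{y\in Y}$ has bounded norm. Taking $F=g_{\tau_1}\otimes\dots\otimes g_{\tau_k}$, we conclude that
\[ \theta^{2k}\,\#Y\le\sum_{y\in Y}\prod_{b=1}^k|Eg_{\tau_b}(y)|^2=\sum_{y\in Y}|\langle F,e_y\rangle|^2\lc\|F\|_2^2\le\|g\|_2^{2k}. \qedhere\]
\end{proof}

\section{A sublevel set estimate}

Let $\Phi=(\Phi_1,\dots,\Phi_N):\bbF^n\to\bbF^N$ be a polynomial map of degree at most $N$, whose coefficients lie in $\bbF$ and have modulus at most $R$, where $R\ge2$. Put
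\[ \mu(\rho)=\sup_{y\in\bbF^N}\big|\{x\in B_2:\ |\Phi(x)-y|\le\rho\}\big|,\qquad\rho\ge1 . \]
Since $\Phi$ has Lipschitz constant $O(R)$ on $B_2$,
\begin{equation}\label{mulow}
\mu(\rho)\gc R^{-\ka n}.
\end{equation}
If $\bbF=\bbR$, we let $\mu_\bbC(\rho)$ denote the same quantity for $\Phi$ regarded as a map from $\bbC^n$ to $\bbC^N$.

\begin{proposition}\label{ball}
If $X$ is $\rho$-thin, then for every $\eps>0$,
\[ |B_1\cap\Phi^{-1}(X)|\le CR^\eps\mu(\rho), \]
where $C$ depends only on $n$, $N$, $\eps$ and the constants $C_D$. If $\bbF=\bbR$, the same holds with $\mu_\bbC(\rho)^{1/2}$ in place of $\mu(\rho)$.
\end{proposition}

We first set up a sequence of weights, then prove an upper and a lower bound for them.

\medskip
{\sl Charts.} We construct finite families $\cG_0\subset\cG_1\subset\cdots$ of nonzero polynomials on $\bbF^n$, starting with $\cG_0=\{x_1,\dots,x_n\}$. A {\it chart of level $l$} is an $n$-tuple $u=(u_1,\dots,u_n)$, with entries in the disjoint union of $\{\Phi_1,\dots,\Phi_N\}$ and $\cG_l$, whose Jacobian determinant $\Delta_u$ over $\bbF$ is not identically zero.

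Let $u$ be a chart of level $l$. Let $\varphi$ be a coordinate $x_j$ or the Jacobian of a chart of level $l$. Counting monomials shows that the $n+1$ polynomials $u_1,\dots,u_n,\varphi$ satisfy a nontrivial relation of bounded degree, with coefficients in $\bbF$:
\begin{equation}\label{relation}
\sum_ja_j(u(x))\,\varphi(x)^j=0 .
\end{equation}
Fix one such relation for each pair $(u,\varphi)$. We obtain $\cG_{l+1}$ by adding to $\cG_l$ all the nonzero polynomials $(\partial^\alpha a_j)\circ u$, $|\alpha|\ge0$, each rescaled so that its largest coefficient has modulus $1$. The number of members of $\cG_l$ and their degrees are bounded in terms of $n$, $N$ and $l$.

At a point $x$, give each $\Phi_j$ the size $v(\Phi_j)=\rho$ and each $g\in\cG_l$ the size $v(g)=|g(x)|$. Where no member of $\cG_l$ vanishes, define
\[ \cJ_l(x)=\max_u\frac{|\Delta_u(x)|}{v(u_1)\cdots v(u_n)}, \]
the maximum being over the charts of level $l$. Rescaling a member of $\cG_l$ does not affect these quotients. The chart $(x_1,\dots,x_n)$ shows that
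\begin{equation}\label{mono}
1\le\cJ_0\le\cJ_1\le\cdots\qquad\text{on }B_1 .
\end{equation}

Fix an integer $L\ge1$, on which the constants in this section may depend. Let $D_L$ bound the degrees in $\cG_L$, and put
\[ Z=\{x\in B_1:\ |g(x)|\ge R^{-\ka nD_L}\text{ for all }g\in\cG_L\}. \]
A polynomial of degree at most $D_L$ whose largest coefficient has modulus $1$ satisfies $|\{x\in B_1:|g(x)|<s\}|\lc s^{1/D_L}$, by the Remez inequality. Hence
\begin{equation}\label{exc}
|B_1\setminus Z|\lc R^{-\ka n}.
\end{equation}

\begin{lemma}\label{up}
We have $\displaystyle\int_{Z\cap\Phi^{-1}(X)}\cJ_L(x)^\ka\,dx\lc(\log R)^n$.
\end{lemma}

\begin{proof}
It is enough to treat the quotient belonging to one chart. Write the chart as $u=(\pi\circ\Phi,g_1,\dots,g_{n-k})$, where $\pi:\bbF^N\to\bbF^k$ is a coordinate projection and $g_j\in\cG_L$. For $w\in\bbF^{n-k}$ put
\[ \Sigma_w=\Phi\big(\{x:\ \Delta_u(x)\ne0,\ g_j(x)=w_j\text{ for all }j\}\big). \]
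The real Jacobian of $u$ has modulus $|\Delta_u|^\ka$. By B\'ezout's theorem, $u$ has bounded multiplicity on $\{\Delta_u\ne0\}$. Changing variables, we bound the contribution of $u$ by a constant times
\begin{equation}\label{fub}
\int_{R^{-\ka nD_L}\le|w_j|\le C}\rho^{-\ka k}\,|\pi(X\cap\Sigma_w)|\,\frac{dw}{|w_1\cdots w_{n-k}|^\ka}.
\end{equation}
For $k=0$ the factor $|\pi(X\cap\Sigma_w)|$ is to be read as $1$.

Let $k\ge1$ and $\Sigma_w\neq\emptyset$. The set $\Sigma_w$ has bounded complexity. It is the image of a $k$-dimensional $\bbF$-analytic manifold under an $\bbF$-analytic immersion. So its regular points form a $k$-manifold of bounded complexity. The remaining points form a set of smaller dimension, which $\pi$ maps to a null set. Since $X$ is $\rho$-thin, $|\pi(X\cap\Sigma_w)|\lc\rho^{\ka k}$. Thus \eqref{fub} is $O((\log R)^{n-k})$.
\end{proof}

\begin{lemma}\label{down}
Let $x^0\in Z$, $l<L$ and $B\ge1$. If $\cJ_{l+1}(x^0)\le B\cJ_l(x^0)$, then
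\[ \mu(\rho)\gc\big(B^n\cJ_l(x^0)\big)^{-\ka}. \]
\end{lemma}

\begin{proof}
Let $u$ be a chart of level $l$ at which the maximum $\cJ_l(x^0)$ is attained. Then $\Delta_u(x^0)\ne0$ by \eqref{mono}. All sizes are taken at $x^0$, and we write $v_b=v(u_b)$ and $w^0=u(x^0)$. For a constant $0<c\le1/(4n)$, to be fixed in Step 3, put
\[ W=\{w\in\bbF^n:\ |w_b-w_b^0|<c\,v_b/B,\ 1\le b\le n\}. \]
Let $\cU$ be the connected component of $u^{-1}(W)$ that contains $x^0$.

\smallskip
{\sl Step 1. The coefficients are nearly constant on $W$.} Let $a=\partial^\alpha a_j\not\equiv0$, where $a_j$ comes from one of the relations \eqref{relation} for $u$. A constant multiple of $a\circ u$ lies in $\cG_{l+1}$, so $a(w^0)\ne0$. Replacing $u_b$ by $a\circ u$ multiplies the Jacobian by $(\partial_ba)\circ u$. The hypothesis therefore gives
\[ v_b\,|\partial_ba(w^0)|\le B\,|a(w^0)| . \]
By iteration, $v^\alpha|\partial^\alpha a_j(w^0)|\le B^{|\alpha|}|a_j(w^0)|$. Taylor's formula now shows that every $a_j\not\equiv0$ satisfies
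\begin{equation}\label{const}
|a_j(w)/a_j(w^0)-1|\le e^{nc}-1\le1/2,\qquad w\in W .
\end{equation}

\smallskip
{\sl Step 2. The functions $\varphi$ cannot cross a gap annulus.} Let $x\in\cU$ and $\varphi(x)\ne0$. The two largest terms in \eqref{relation} have comparable moduli. By \eqref{const}, $|\varphi(x)|$ is then comparable to one of the numbers
\[ |a_j(w^0)/a_{j'}(w^0)|^{1/(j'-j)},\qquad j<j',\quad a_j,\,a_{j'}\not\equiv0 . \]
So the connected set $|\varphi|(\cU)$ lies in the union of $\{0\}$ and boundedly many intervals $[s,Cs]$ with $s>0$. It follows that
\begin{equation}\label{harnack}
C^{-1}|\varphi(x^0)|\le|\varphi(x)|\le C|\varphi(x^0)|,\qquad x\in\cU ,
\end{equation}
with $C$ independent of $c$. This applies to each coordinate $x_j$ and to the Jacobian of each chart of level $l$.

\smallskip
{\sl Step 3. The size and position of $\cU$.} By \eqref{harnack}, $\cU$ is bounded and $\Delta_u$ has no zero in it. As $\cU$ is also relatively closed in $u^{-1}(W)$, the map $u:\cU\to W$ is a proper local diffeomorphism, hence a covering. Since $W$ is convex, it is a diffeomorphism. Using \eqref{harnack} again,
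\begin{equation}\label{vol}
|\cU|\gc|W|\,|\Delta_u(x^0)|^{-\ka}\gc c^{\ka n}\big(B^n\cJ_l(x^0)\big)^{-\ka}.
\end{equation}

Let $h$ be one of the $\Phi_j$ or one of the $x_j$, and let $u'$ be obtained from $u$ by replacing $u_b$ with $h$. By Cramer's rule, the derivative of $h\circ u^{-1}$ with respect to $w_b$ is $(\Delta_{u'}/\Delta_u)\circ u^{-1}$. Either $\Delta_{u'}\equiv0$ or $u'$ is a chart of level $l$. The maximality of $u$ gives $|\Delta_{u'}/\Delta_u|\le v(h)/v_b$ at $x^0$. By \eqref{harnack} this bound persists on $\cU$, up to a constant. Integrating along segments in $W$, we get
\[ |h(x)-h(x^0)|\le Cc\,v(h),\qquad x\in\cU . \]
Recall that $v(\Phi_j)=\rho$ and $v(x_j)\le1$. For a small fixed $c$ we thus have $\cU\subset B_2$ and $|\Phi-\Phi(x^0)|\le\rho$ on $\cU$. Then $\mu(\rho)\ge|\cU|$, and \eqref{vol} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ball}]
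We claim that
\begin{equation}\label{point}
\cJ_L(x)\gc R^{-n^2/L}\mu(\rho)^{-1/\ka},\qquad x\in Z .
\end{equation}
If $\cJ_L(x)\ge R^n$, this follows from \eqref{mulow}. Otherwise, by \eqref{mono}, there is $l<L$ with $\cJ_{l+1}(x)\le R^{n/L}\cJ_l(x)$. Then \eqref{point} follows from Lemma \ref{down} and $\cJ_L\ge\cJ_l$.

Combining \eqref{point} with Lemma \ref{up}, \eqref{exc} and \eqref{mulow}, we obtain
\[ |B_1\cap\Phi^{-1}(X)|\lc R^{\ka n^2/L}(\log R)^n\mu(\rho). \]
It remains to take $L>2n^2/\eps$.

If $\bbF=\bbR$, the relations \eqref{relation} remain true on $\bbC^n$. So we may apply Lemma \ref{down} and \eqref{mulow} over $\bbC$, with the same families $\cG_l$ and the same real point. This gives \eqref{point} with $\mu_\bbC(\rho)^{-1/2}$ as the last factor, and also $\mu_\bbC(\rho)^{1/2}\gc R^{-n}$. The second assertion follows as before.
\end{proof}

\section{Proof of Theorem \ref{polthm}}

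We may assume $N\ge1$. Given $\eps>0$, fix $H\ge M$ so large that $M\le H^\eps$. For a cube $I\subset Q$ put $\cK(I)=\cK(S,B_2\times I)$. If $I\in\cD_j$, let $\Br_If(x)$ be the $M$-th largest of the numbers $|Tf_\tau(x)|$, where $\tau\in\cD_{j+1}$ and $\tau\subset I$. The main step is the inequality
\begin{equation}\label{broad}
\|\Br_If\|_{L^q(B_1)}\lc R^\eps\,\cK(I)\,\|f_I\|_p .
\end{equation}
The substitution that maps $Q$ onto $I$ preserves the degree of $S$ and multiplies the bound for its coefficients by at most $C(N)$. It changes both sides of \eqref{broad} by the same factor. So we may assume that $I=Q$, and also that $\|f\|_p=1$. We abbreviate $\cK=\cK(Q)$.

Write $S(x,t)=S(x,0)+P_{\Phi(x)}(t)$. Then $\Phi$ is as in Section 5, and $|Tg(x)|=|Eg(\Phi(x))|$. Propositions \ref{trace} and \ref{ball} give
\begin{equation}\label{level}
|\{x\in B_1:\ \Br_Qg(x)>\theta\}|\lc R^\eps\mu(\rho),\qquad\rho^\ka=\theta^{-2}\|g\|_2^2 ,
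\end{equation}
the set being empty unless $\rho>1$.

\medskip
{\sl Covering a ball by flat rectangles.} For a cube $I\subset Q$, let $m(I)$ be the supremum of $|U|$ over the sets $U\subset B_2$ for which $U\times I$ is flat. We claim that if $I$ has side $\ell\le\rho^{-1/2}$, then
\begin{equation}\label{cover}
\mu(\rho)\lc(1+\rho\ell)^\ka\,m(I).
\end{equation}
Let $t_0\in I$. On a set $\{x\in B_2:|\Phi(x)-y|\le\rho\}$, the values $P'_{\Phi(x)}(t_0)$ fill a subset of $\bbF$ of diameter $O(\rho)$. Split the set into $O((1+\rho\ell)^\ka)$ parts $U$, on each of which these values differ by at most $1/\ell$. For $x,x'\in U$, the polynomial $P_{\Phi(x)-\Phi(x')}$ has derivative at most $1/\ell$ at $t_0$ and second derivative $O(\rho)$ on $Q$. Its oscillation over $I$ is therefore $O(1+\rho\ell^2)=O(1)$. Lemma \ref{tol} now gives \eqref{cover}.

We use \eqref{cover} in two ways. First take $\ell=1/\rho$. Since $m(I)\le\cK^q|I|^{-q/p'}$, we get
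\begin{equation}\label{first}
\mu(\rho)\lc\cK^q\rho^{\ka q/p'} .
\end{equation}
Next partition $Q$ into $\nu\approx\rho^{\ka/2}$ cubes $I$ of side $1/\lceil\rho^{1/2}\rceil$, and average \eqref{cover} over them. H\"older's inequality yields
\[ \mu(\rho)\lc\sum_Im(I)=\nu^{q/p'}\sum_I\big(m(I)^{1/q}|I|^{1/p'}\big)^q\le\nu^{q/p'+1-q/r}\,\cK^q . \]
Because $1-q/r=\min(1,q/p)\le q/p$, this shows that
\begin{equation}\label{second}
\mu(\rho)\lc\cK^q\rho^{\ka q/2} .
\end{equation}

\medskip
{\sl A weak type estimate.} We now prove
\begin{equation}\label{weak}
|\{x\in B_1:\ \Br_Qf(x)>\theta\}|\lc R^\eps\,\cK^q\,\theta^{-q},\qquad\theta>0 .
\end{equation}
If $p\ge2$, then $\|f\|_2\le1$, and \eqref{weak} follows from \eqref{level} and \eqref{second}.

If $p<2$, define $h$ by $h^{1-p}=\theta/2$ and put $g=f\chi_{\{|f|\le h\}}$. Then $\|f-g\|_1\le\theta/2$, so $\Br_Qf\le\Br_Qg+\theta/2$. Moreover,
\[ (\theta/2)^{-2}\|g\|_2^2\le(\theta/2)^{-2}h^{2-p}=(\theta/2)^{-p'} . \]
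Thus \eqref{weak} follows from \eqref{first} and \eqref{level}, applied to $g$ and $\theta/2$.

To pass to \eqref{broad}, note that $\Br_Qf\le1$. Also $\cK^q\gc R^{-\ka n}$, because the product of $Q$ with a ball of radius $c/R$ is flat. Hence the points where $\Br_Qf\le R^{-\ka n/q}$ contribute $O(\cK^q)$ to $\int_{B_1}(\Br_Qf)^q$. By \eqref{weak} the other points contribute $O(\cK^qR^\eps\log R)$. Since $q>1$, this proves \eqref{broad}.

\medskip
{\sl Summation over the scales.} Let $j_0$ be the least integer with $H^{j_0}\ge C_0R$. Here $C_0=C_0(n,N)$ is chosen so that $B_1\times I$ is flat for every $I\in\cD_{j_0}$. For these cubes H\"older's inequality gives
\begin{equation}\label{last}
\|Tf_I\|_{L^q(B_1)}\le|B_1|^{1/q}|I|^{1/p'}\|f_I\|_p\le\cK(I)\|f_I\|_p .
\end{equation}
If $I\in\cD_j$, fewer than $M$ of its subcubes $\tau\in\cD_{j+1}$ satisfy $|Tf_\tau(x)|>\Br_If(x)$. Hence $|Tf_I|\le M\max_\tau|Tf_\tau|+H^\ka\Br_If$. Iterating,
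\[ |Tf|\le M^{j_0}\Big(\max_{I\in\cD_{j_0}}|Tf_I|+H^\ka\sum_{j<j_0}\max_{I\in\cD_j}\Br_If\Big). \]
Bound each maximum by an $\ell^q$ sum, and apply \eqref{broad} and \eqref{last}. For each $j$, H\"older's inequality and the definition of the Knapp constant give
\[ \Big(\sum_{I\in\cD_j}\cK(I)^q\|f_I\|_p^q\Big)^{1/q}\le\big\|(\cK(I))_{I\in\cD_j}\big\|_{\ell^r}\|f\|_p\le\cK(Q)\|f\|_p . \]
Finally $M^{j_0}\le H^{\eps j_0}\lc R^\eps$ and $j_0\lc\log R$. Therefore $\|Tf\|_{L^q(B_1)}\lc R^{3\eps}\cK(Q)\|f\|_p$. As $\eps$ is arbitrary, the theorem follows. \qed

\section{Proofs of Theorems \ref{main} and \ref{anthm}}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{lower}, only the upper bound remains. We may assume that $\la$ is large, since $\cK(\la S,\Omega)\gc1$ for bounded $\la$. Put $\eta=\la^{-\eps}$ and fix an integer $N\ge1/\eps$. Cover the support of $\psi$ by $O(\eta^{-\ka(n+1)})$ boxes $(x_*+\eta B_1)\times(t_*+\eta Q)$ which meet it, with the cubes $t_*+\eta Q$ taken from one grid. It suffices to estimate the part of $T_\la$ belonging to each box.

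For one box write
\begin{equation}\label{taylor}
\la S(x_*+\eta x,\,t_*+\eta t)=\widetilde S(x,t)+\mathcal E(x,t),
\end{equation}
where $\widetilde S$ is the Taylor polynomial of degree $N$. Its coefficients are $O(\la)$. On any fixed bounded set, $\mathcal E$ and each of its derivatives are $O(\la\eta^{N+1})=O(\eta)$. So on $B_1\times Q$ the amplitude $e^{i\Re\mathcal E}\psi(x_*+\eta x,t_*+\eta t)$ agrees with a function whose Fourier transform has bounded $L^1$ norm. By the observation at the start of Section 2 and Theorem \ref{polthm}, the rescaled part of $T_\la$ has norm $O(\la^\eps\cK(\widetilde S,B_2\times Q))$.

For large $\la$, the rescaling maps $B_2\times Q$ into $\Omega$, and $|\mathcal E|\le1/8$ on $B_2\times Q$. A rectangle which is $\frac12$-flat for $\widetilde S$ is then flat for the left side of \eqref{taylor}. The operator norm and the Knapp constant scale in the same way. So Lemma \ref{tol} shows that the original part of $T_\la$ has norm $O(\la^\eps\cK(\la S,\Omega))$. Summing over the boxes gives \eqref{mainest} with $(2n+3)\eps$ in place of $\eps$.
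\end{proof}

For Theorem \ref{anthm} we need the semicontinuity theorem of Demailly and Koll\'ar.

\begin{theorem}{\rm (\cite{DK}; Main Theorem 0.2)}\label{DKthm}
Let $\phi\not\equiv-\infty$ be plurisubharmonic on a ball about $0\in\bbC^m$, and suppose that $e^{-2c'\phi}$ is integrable near $0$. If $0<c<c'$, there is a neighborhood of $0$ on which $e^{-2c\phi'}\to e^{-2c\phi}$ in $L^1$ as the plurisubharmonic function $\phi'$ tends to $\phi$ in $L^1_{\rm loc}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{anthm}]
By Theorem \ref{main}, $\sigma(S)$ is the supremum of the $\sigma$ for which
\begin{equation}\label{knappdecay}
|U|\,|I|^\beta\lc\la^{-q\sigma}
\end{equation}
holds for all rectangles in some neighborhood of the origin that are flat for $\la S$.

\smallskip
{\sl Step 1. The upper bounds for $\sigma(S)$.} Assume \eqref{knappdecay}. For small $\ell$, let $I$ be the cube of side $\ell$ centered at $0$. Let $U_\ell$ be the set of $x$ near $0$ with $\sum_j|A_j(x)|\ell^j\le1/(4\la)$. Then $U_\ell\times I$ is flat for $\la S$. Consequently, the part of $\{G\le1/(4\la)\}$ on which $\ell^\beta\le|s|<(2\ell)^\beta$ has measure
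\[ O(|U_\ell|\,\ell^{\ka\beta})=O\big(\min(\la^{-q\sigma},\ell^{\ka\beta})\big). \]
Summing over dyadic $\ell$, we find that $\{G\le1/(4\la)\}$ has measure $O(\la^{-q\sigma}\log\la)$ near the origin of $\bbF^{n+1}$. So $G^{-\ka c}$ is integrable there if $\ka c<q\sigma$. This proves $\sigma(S)\le\ka c_\bbF/q$.

\smallskip
{\sl Step 2. The lower bound for $\bbF=\bbC$.} For $z=(x^0,t^0)$ near the origin put
\[ A_j^z(x)=\frac1{j!}\big(\partial_t^jS(x,t^0)-\partial_t^jS(x^0,t^0)\big), \]
and define $G_z$ by \eqref{G} with $A_j^z$ in place of $A_j$. On a fixed ball about the origin, $\log G_z$ is plurisubharmonic, and $G_z\to G$ uniformly as $z\to0$. By the compactness theorem for plurisubharmonic functions, $\log G_z\to\log G$ in $L^1_{\rm loc}$. Let $0<c<c_\bbC$. Theorem \ref{DKthm} provides a neighborhood of the origin on which $\int G_z^{-2c}\lc1$ for all small $z$.

Now let $U\times I$ be flat for $\la S$ and close enough to the origin. Let $I$ have center $t^0$ and side $\ell$, and choose $x^0\in U$. Cauchy's inequalities give $|A_j^z(x)|(\ell/2)^j\le1/\la$ for $x\in U$ and $j\ge1$. Thus $G_z\le1/\la$ on $U\times\{|s|\le(\ell/4)^\beta\}$. Chebyshev's inequality yields $|U||I|^\beta\lc\la^{-2c}$. Hence $\sigma(S)\ge2c_\bbC/q$, and $(i)$ is proved.

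\smallskip
{\sl Step 3. The lower bound for $\bbF=\bbR$.} Let $U\times I$ be a real rectangle near the origin which is flat for $\la S$, with $\la$ large. Let $\eta=\la^{-\eps}$ and $N\ge1/\eps$ as before. At the cost of a factor $O(\eta^{-n-\beta})$ in $|U||I|^\beta$, we may assume that $U=x_*+\eta\widetilde U$ with $\widetilde U\subset B_1$, and that $I=[t_*,t_*+\ell)$ with $\ell\le\eta$.

Let $\widetilde S$ be the Taylor polynomial of degree $N$ of $\la S(x_*+\eta x,t_*+\ell t)$. Since $S$ is analytic, the remainder is at most $1/8$ for complex $x$ and $t$ with $|x|,|t|\le2$. Write $\widetilde S(x,t)=\widetilde S(x,0)+P_{\Phi(x)}(t)$. The rectangle $\widetilde U\times[0,1)$ is $2$-flat for $\widetilde S$, so $\Phi(\widetilde U)$ lies in an open ball of radius $C(N)$. Such a ball is $1$-thin, with constants depending only on $N$. The second assertion of Proposition \ref{ball} gives
\[ |\widetilde U|\lc\la^\eps\mu_\bbC(1)^{1/2}. \]
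By the definition of $\mu_\bbC(1)$ and Lemma \ref{tol}, the complex ball $B_2$ has a subset of measure $\gc\mu_\bbC(1)$ whose product with the unit square is $\frac12$-flat for $\widetilde S$. Undoing the rescaling, we obtain a complex rectangle $U'\times I'$ near the origin which is flat for $\la S$, with
\[ |U|\lc\la^\eps|U'|^{1/2},\qquad|I|=|I'|^{1/2}. \]
By Step 2, $|U||I|^\beta\lc\la^{\eps-c}$ for every $c<c_\bbC$. Since $\eps$ is arbitrary, $\sigma(S)\ge c_\bbC/q$.
\end{proof}

\end{document}
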